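\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\BH}{\mathbb H}
\newcommand{\BN}{\mathbb N}
\newcommand{\BZ}{\mathbb Z}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\rank}{rank}
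\DeclareMathOperator{\const}{const}

\begin{document}

\title[Regular families of curves]{Deciding when two regular families of curves are of the same type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm to decide whether two families of closed curves in a surface, each described by a finite automaton, differ by a mapping class. We also solve Whitehead's problem for rational subsets of free groups. On a closed surface, every such family determines a canonical finite set of curves whose stabiliser agrees with that of the family up to finite index.
\end{abstract}

\maketitle

\section{Introduction}

Whitehead \cite{Whitehead} showed how to decide whether two elements of a finitely generated free group $F$ lie in the same orbit of $\Aut(F)$. McCool \cite{McCool} proved that the stabilisers are finitely presented, and Gersten \cite{Gersten} extended the theory from elements to finitely generated subgroups. For surface groups the orbit problem was solved by Levitt and Vogtmann \cite{LV}, and in polynomial time by Souto and Vo \cite{SV}. Dahmani and Guirardel \cite{DG} solved it for tuples of elements in any hyperbolic group.

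Elements and finitely generated subgroups are the simplest examples of \emph{rational subsets}, the sets of elements represented by the words which some finite automaton accepts. In a free group these sets form a Boolean algebra, and they include finitely generated submonoids, double cosets of finitely generated subgroups, and sets defined by forbidding finitely many subwords. Silva and Weil \cite{SW} studied whether the orbit of an element meets a rational subset. To our knowledge, the orbit problem for the rational subsets themselves has remained open. The difficulty is that a rational subset comes with no distinguished finite set of elements to which the algorithms above could be applied. Our first result solves this problem:

\begin{theorem}\label{thm-free}
Let $F$ be a free group of finite rank at least $2$. There is an algorithm which, given rational subsets $R_1,\dots,R_k$ and $R_1',\dots,R_k'$ of $F$, decides whether some $\phi\in\Aut(F)$ satisfies $\phi(R_i)=R_i'$ for all $i$, and finds such a $\phi$ if there is one. The stabiliser of $(R_1,\dots,R_k)$ in $\Aut(F)$ is finitely presented, and generators for it can be computed.
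\end{theorem}

The question has a topological counterpart. Let $\Sigma$ be a compact connected orientable surface with $\chi(\Sigma)<0$, and let $\Map^\pm(\Sigma)$ be its mapping class group, orientation reversing classes included. Fix a finite generating set of $\pi_1(\Sigma)$, which we take to be a basis if $\Sigma$ has boundary. By a \emph{curve} we mean the conjugacy class of a non-trivial element which is not a proper power. A non-empty word is \emph{straight} if all its powers are geodesic. A family $\CC$ of curves is \emph{regular} if the straight words representing positive powers of members of $\CC$ form a regular language.

Finite families are regular. So are the family of all curves in a subsurface, the family of curves with a power carried by a given train track, and the family of curves with a power conjugate into a given finitely generated subgroup. Boolean combinations of regular families are regular. As for single curves, two families are \emph{of the same type} if a mapping class carries one onto the other. Our main result is the following:

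\begin{theorem}\label{thm-main}
Let $\Sigma$ be a compact connected orientable surface with $\chi(\Sigma)<0$. There is an algorithm which decides whether two regular families $\CC,\CC'$ of curves are of the same type, and if they are finds $\phi\in\Map^\pm(\Sigma)$ with $\phi(\CC)=\CC'$. The stabiliser of a regular family is finitely presented, and generators for it can be computed.
\end{theorem}

For closed surfaces the reason is a rigidity phenomenon. From the point of view of the mapping class group, a regular family differs from a finite one only by a finite amount of information.

\begin{theorem}\label{thm-structure}
Let $\Sigma$ be closed. One can associate to every regular family $\CC$ a finite, possibly empty, set $\Gamma(\CC)$ of unoriented curves in such a way that $\Gamma(\phi(\CC))=\phi(\Gamma(\CC))$ for all $\phi\in\Map^\pm(\Sigma)$, and that $\Stab(\CC)$ has finite index in $\Stab(\Gamma(\CC))$.
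\end{theorem}

\begin{corollary}\label{cor-pA}
If $\Sigma$ is closed, a regular family which is invariant under a pseudo-Anosov mapping class either is empty or consists of all curves.
\end{corollary}

The basic strategy is to measure the complexity of a set by the rank of a matrix. A rational subset defines an invariant relation on the group, and a regular family defines invariant relations on its boundary. We cut the underlying set in two and take the rank, over the field with two elements, of the part of the relation which crosses the cut. This rank controls the size of an automaton, and it is a submodular function of the cut. We use submodularity in two ways:
\begin{itemize}
\item In a free group it gives peak reduction.
\item On the boundary circle of a closed surface group, the defect in the submodular inequality is an integer-valued measure on the space of geodesics. The support of this measure is a finite set of closed geodesics, and this produces $\Gamma(\CC)$.
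\end{itemize}

Several ingredients have a history. Cut-rank and its submodularity are familiar from graph theory \cite{OS}. Our proof of peak reduction follows the pattern of Higgins and Lyndon \cite{HL}, in the language of Culler and Vogtmann \cite{CV}, and the finite presentation argument goes back to McCool. The quotient spaces which define our measure are modelled on the granules of Forney and Trott \cite{FT}. The measure is in the spirit of Bonahon's geodesic currents \cite{Bonahon}; see \cite{MGT} for currents obtained from length functions on curves. Lemma \ref{lem-chain} adapts to groups a decomposition of cyclic languages due to B\'eal, Carton and Reutenauer \cite{BCR,Carton}.

\begin{remark}
Unlike \cite{SV}, we make no claim of polynomial running time. We also do not treat rational sets of \emph{elements} of closed surface groups. Theorem \ref{thm-free} fails for context-free subsets: the set $F$ is its own orbit, and it is undecidable whether a context-free subset equals $F$.
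\end{remark}

In section \ref{sec-prelim} we fix terminology and recall cut-rank. Section \ref{sec-automata} lists the operations on automata that we need. We deal with free groups, and hence with surfaces with boundary, in section \ref{sec-free}, and with closed surfaces in section \ref{sec-closed}.

\section{Preliminaries}\label{sec-prelim}

From now on $\pi$ is either a non-abelian free group with a finite basis $X$, or the fundamental group of a closed orientable surface of genus at least $2$ with a finite generating set $X$. Words are written in the alphabet $X^\pm=X\cup X^{-1}$.

\subsection{Terminology}
Let $\partial^2\pi$ be the space of ordered pairs of distinct points of the boundary $\partial\pi$. A \emph{line} is an oriented bi-infinite geodesic in the Cayley graph. Its \emph{label} is the bi-infinite word it spells, and its endpoints form an element of $\partial^2\pi$. An \emph{axis} of a curve is the pair $(\gamma^-,\gamma^+)$ of fixed points of an element $\gamma$ representing it.

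Let $L\subset\partial^2\pi$ be closed and $\pi$-invariant. We write $\Per(L)$ for the family of curves whose axes lie in $L$, and $W(L)$ for the set of labels of lines with endpoints in $L$. The set $W(L)$ is a subshift, and it determines $L$. We say that $L$ is \emph{sofic} if $W(L)$ is the set of labels of bi-infinite paths in a finite directed labelled graph. Such a graph is a \emph{presentation} of $L$, and $\size(L)$ is the least number of vertices of a presentation. The number of sofic sets of size at most $m$ is bounded by a computable function of $m$.

The \emph{follower set} of a left-infinite word in a subshift is the set of right-infinite words which complete it to an element of the subshift. A subshift with at most $m$ non-empty follower sets has a presentation with at most $m$ vertices, namely the follower sets themselves. Since $\pi$ is hyperbolic it has finitely many cone types \cite{Epstein}. Hence geodesic words form a regular language, and $\partial^2\pi$ itself is sofic. We refer to \cite{LM} for sofic shifts and to \cite{FM} for mapping class groups.

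\subsection{Cut-rank}
All vector spaces and ranks are over the field with two elements. Let $K\subset\Omega\times\Omega$ be a relation on a set $\Omega$, regarded as a matrix of zeros and ones. For disjoint $A,B\subset\Omega$, let $\rho(A,B)$ be the rank of the submatrix with rows $A$ and columns $B$. It is monotone and subadditive in each variable. A matrix of rank $m$ has at most $2^m$ distinct rows. A relation which is a union of $m$ product sets also has at most $2^m$ distinct rows, and so has rank at most $2^m$.

Let $E(A)$ be the vector space with basis $A$. Extend $K$ linearly in the first variable, and put
$$N(A)=\{u\in E(A)\ :\ K(u,\eta)=0\text{ for all }\eta\notin A\}.$$
Then $\rho(A,A^c)=\dim E(A)/N(A)$. It follows directly from the definition that
\begin{equation}\label{eq-meet}
N(A)\cap N(B)=N(A\cap B),\qquad N(A)+N(B)\subset N(A\cup B).
\end{equation}

\begin{lemma}\label{lem-submod}
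The function $f(A)=\rho(A,A^c)$ satisfies $f(A\cap B)+f(A\cup B)\le f(A)+f(B)$. The same is true for $f(A)=\rho(A^c,A)$.
\end{lemma}

\begin{proof}
If $\Omega$ is finite then $f(A)=|A|-\dim N(A)$, and the inequality follows from \eqref{eq-meet}. In general, a rank is the supremum of the ranks of finite submatrices, so we apply the finite case to large finite subsets of $\Omega$. For the last claim, transpose $K$.
\end{proof}

\section{Some things we can do with automata}\label{sec-automata}

\subsection*{(R1) Move and compare rational subsets of a free group}
By Benois' theorem \cite{Benois}, the reduced words representing the elements of a rational subset of a free group form a regular language, and an automaton for it can be computed. So we can decide whether two rational subsets are equal. We get the image of a rational subset under an automorphism by substituting words for letters.

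\subsection*{(R2) Straighten quasi-geodesics}
Let $\CG$ be a finite labelled graph whose bi-infinite paths spell quasi-geodesics with known constants. Consider all paths in the Cayley graph with these labels, and let $L$ be the set of their pairs of endpoints. Then $L$ is invariant. It is also closed, because a sequence of such paths whose endpoints converge in $\partial^2\pi$ meets a fixed bounded set, and therefore subconverges.

The set $L$ is sofic, and we can compute a presentation. Indeed, the Morse lemma gives a computable $D$ with the following property. A line has its endpoints in $L$ if and only if it can be traversed alongside one of our paths, at distance at most $D$, with the path advancing at most $D$ steps for each step of the line. We obtain a presentation by recording the current vertex of $\CG$, the current difference between the line and the path, and the current vertex in a presentation of $\partial^2\pi$.

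Whether $w^\infty$ belongs to $W(L)$ depends only on the relation which $w$ induces on the vertices of a presentation. Hence $\Per(L)$ is a regular family. This accounts for the examples in the introduction.

\subsection*{(R3) Move and compare sofic sets}
Given $\phi\in\Aut(\pi)$ and a presentation of $L$, replace every letter by a word for its image and run (R2). The result is a presentation of $\phi(L)$. Two sofic sets are equal if and only if their subshifts have the same finite subwords. This is an equality of regular languages, so we can decide it.

\subsection*{(R4) Replace a regular family by sofic sets}
Let $\CC$ be a regular family and put $\CC_1=\CC$. Inductively, let $L_i\subset\partial^2\pi$ be the closure of the set of axes of the curves in $\CC_i$, and let
$$\CC_{i+1}=\begin{cases}\Per(L_i)\setminus\CC&\text{if $i$ is odd,}\\ \Per(L_i)\cap\CC&\text{if $i$ is even.}\end{cases}$$
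We call $L_1\supset L_2\supset\cdots$ the \emph{chain} of $\CC$.

\begin{lemma}\label{lem-chain}
The sets $L_i$ are sofic and are empty from some point on, and the chain can be computed. An automorphism of $\pi$ carries $\CC$ onto a regular family $\CC'$ if and only if it carries the chain of $\CC$ onto that of $\CC'$.
\end{lemma}

\begin{proof}
We start with an observation. Suppose that the bi-infinite paths of a finite graph have geodesic labels, and that one of them labels a line with endpoints $(\gamma^-,\gamma^+)$. The line stays at bounded distance from $\langle\gamma\rangle$. So two of its vertices differ by a positive power of $\gamma$ and correspond to the same vertex of the graph. Hence some closed path in the graph represents a conjugate of a positive power of $\gamma$. In particular, every curve has a positive power represented by a straight word.

Choose a homomorphism $\theta$ from the semigroup of non-empty words onto a finite semigroup $M$, which recognises both the geodesic words and the language defining $\CC$. For $s,t\in M$ write $s\preceq t$ if $s$ is obtained from $t$ by multiplying, or not, on the left and on the right. Let $\CE$ be the set of idempotents which are images of geodesic words. Every word with image in $\CE$ is straight, and every straight word has a power with image in $\CE$.

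For $\CF\subset\CE$, let $\CC(\CF)$ be the family of curves with a positive power represented by a word in $\theta^{-1}(\CF)$, and put
$$\CF^\uparrow=\{e\in\CE\ :\ f\preceq e\text{ for some }f\in\CF\}.$$
Let $Y$ be the subshift of those bi-infinite words all of whose finite subwords are subwords of elements of $\theta^{-1}(\CF)$. It has a computable presentation. Since $\CF$ consists of idempotents, $Y$ is the closure of the set of periodic words $w^\infty$ with $\theta(w)\in\CF$. So the endpoints of the lines labelled by $Y$ form the closure $L$ of the set of axes of $\CC(\CF)$. By (R2), $L$ is sofic and computable. If $\theta(w)\in\CE$, then $w^\infty\in Y$ if and only if $\theta(w)\in\CF^\uparrow$. Together with the initial observation this gives
$$\Per(L)=\CC(\CF^\uparrow).$$

Let $\CF_1\subset\CE$ consist of the images of words in the language defining $\CC$. By induction $\CC_i=\CC(\CF_i)$, where $\CF_{i+1}=\CF_i^\uparrow\setminus\CF_1$ for odd $i$ and $\CF_{i+1}=\CF_i^\uparrow\cap\CF_1$ for even $i$. Thus for every $e\in\CF_{i+1}$ there is $f\in\CF_i$ with $f\preceq e$, and exactly one of $e,f$ lies in $\CF_1$. We cannot also have $e\preceq f$. For in a finite semigroup two such idempotents can be written as $e=st$ and $f=ts$, and words $uv$ and $vu$ represent conjugate elements. So the inequality $f\preceq e$ is strict, and $\CF_i$ is empty for $i>|M|$.

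The definition of the chain commutes with automorphisms. Conversely, the chain determines the family: a curve belongs to $\CC$ if and only if it belongs to $\Per(L_i)$ for an odd number of indices $i$.
\end{proof}

\section{The algorithm for free groups}\label{sec-free}

In this section $\pi=F$ is free of rank $n\ge2$. We prove a statement which contains Theorem \ref{thm-free}.

\begin{theorem}\label{thm-tuples}
Consider finite tuples each of whose entries is a rational subset of $F$ or a sofic subset of $\partial^2F$. There is an algorithm which decides whether an automorphism of $F$ carries one such tuple to another, and finds one if it exists. The stabiliser of a tuple is finitely presented, and generators for it can be computed.
\end{theorem}

\subsection*{Step 1: Define norms on the set of bases}
Let $\CB$ be the Boolean algebra of those $A\subset F$ which are joined to their complement by finitely many edges of the Cayley tree. It does not depend on the basis. A \emph{cut function} is a function $d$ on $\CB$ with
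$$d(gA)=d(A),\qquad d(A^c)=d(A),\qquad d(A\cap B)+d(A\cup B)\le d(A)+d(B)$$
for all $g\in F$ and $A,B\in\CB$. Its values lie in $\BN$, or in $\BN^2$ with the lexicographic order.

Bases are ordered. Given a basis $Y$ and $z\in Y^\pm$, let $C(z)\in\CB$ be the set of elements whose reduced word begins with $z$. As $C(z^{-1})=z^{-1}C(z)^c$, we have $d(C(z^{-1}))=d(C(z))$. The \emph{norm} of $Y$ is
$$\Vert Y\Vert=\sum_{y\in Y}d(C(y)).$$

To compare bases, consider a tree with a free cocompact action of $F$ and a base vertex $o$. Each edge cuts the orbit $Fo$, and hence $F$, into two elements of $\CB$. Their common value under $d$ is the \emph{weight} of the edge, and it depends only on the image of the edge in the quotient graph. Collapsing the preimage of a maximal tree of the quotient graph produces the Cayley tree of a basis, well defined up to order and inversion. The norm of this basis is the total weight of the edges outside the maximal tree. Two bases are \emph{adjacent} if they arise in this way from one tree whose quotient has at most two vertices.

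The bases adjacent to $Y$ are easy to list. Let $*$ be an extra symbol, put $C(*)=\{1\}$, and take $Z\subset Y^\pm\cup\{*\}$. Split each vertex of the Cayley tree into two vertices joined by a new edge. One of them carries the directions in $Z$, the other carries those in the complement $Z^c$, and the position of $*$ tells us where to put the base vertex. The weight of the new edge is
$$d(Z):=d\Big(\bigcup_{z\in Z}C(z)\Big).$$
If $a\in Z$ is a letter with $a^{-1}\notin Z$, we can collapse the edges labelled $a$. We get a basis $Y_{Z,a}=Y_{Z^c,a^{-1}}$ with
$$\Vert Y_{Z,a}\Vert=\Vert Y\Vert+d(Z)-d(a),\qquad\text{where }d(a)=d(\{a\})=d(\{a^{-1}\}).$$
Up to order and inversion, these are all the bases adjacent to $Y$. They are the images of $Y$ under Whitehead automorphisms. Since these include Nielsen's generators of $\Aut(F)$, the graph of bases is connected.

\subsection*{Step 2: Reduce peaks}

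\begin{lemma}\label{lem-peak}
Let $Y_1,Y_2$ be adjacent to $Y$, with $\Vert Y_1\Vert\le\Vert Y\Vert$ and $\Vert Y_2\Vert<\Vert Y\Vert$. Then $Y_1$ and $Y_2$ are joined by a path of length at most $4$ whose interior vertices have norm less than $\Vert Y\Vert$.
\end{lemma}

\begin{proof}
Write $Y_1=Y_{Z,a}$ and $Y_2=Y_{Z',b}$. Suppose first that $Z\cap Z'=\emptyset$. Split each vertex of the Cayley tree into three vertices: $v$ carries $Z$, $v'$ carries $Z'$, and $v_0$ carries the rest. Join $v_0$ to $v$ by an edge $e$ and to $v'$ by an edge $e'$. In the quotient graph, the bases $Y$, $Y_1$ and $Y_2$ correspond to the maximal trees $\{e,e'\}$, $\{a,e'\}$ and $\{e,b\}$. Maximal trees with a common edge give adjacent bases.

If $\{a,b\}$ is a maximal tree, its basis is adjacent to $Y_1$ and $Y_2$, and has norm $\Vert Y_1\Vert+\Vert Y_2\Vert-\Vert Y\Vert<\Vert Y\Vert$. If it is not, then both $a$ and $b$ join $v$ to $v'$. In that case $\{a,e\}$ and $\{b,e'\}$ are maximal trees. Each of the two bases they define is adjacent to $Y_1$ and $Y_2$, and their norms add up to $\Vert Y_1\Vert+\Vert Y_2\Vert<2\Vert Y\Vert$. So one of them has norm less than $\Vert Y\Vert$. Either way we have a path of length at most $2$.

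In general, $Z$ and $Z'$ cut $Y^\pm\cup\{*\}$ into four quadrants. If $V,V'$ are opposite quadrants, the symmetry and submodularity of $d$ give
\begin{equation}\label{eq-quadrant}
d(V)+d(V')\le d(Z)+d(Z')<d(a)+d(b).
\end{equation}
We claim that some quadrant $V$ contains a letter $c\in\{a^{\pm1},b^{\pm1}\}$ with $d(V)<d(c)$. If two opposite quadrants contain one of $a^{\pm1}$ and one of $b^{\pm1}$ respectively, this follows from \eqref{eq-quadrant}. Suppose that they never do. Then $a$ and $a^{-1}$ do not lie on the same side of $Z'$, since this would force $b$ and $b^{-1}$ to lie on that side too. So $a$ and $a^{-1}$ lie in opposite quadrants, and $b$ and $b^{-1}$ lie in the other two. The claim now follows by adding the two instances of \eqref{eq-quadrant}.

The quadrant $V$ does not contain $c^{-1}$. So $Y_{V,c}$ is defined, and its norm is less than $\Vert Y\Vert$. Moreover $V$ is disjoint from $Z$ or $Z^c$, and from $Z'$ or its complement. The first case therefore joins $Y_{V,c}$ to each of $Y_1$ and $Y_2$.
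\end{proof}

\begin{lemma}\label{lem-sublevel}
For every $m$, the bases of norm at most $m$ span a connected graph.
\end{lemma}

\begin{proof}
Join two such bases by a path. If the largest norm along the path exceeds $m$, apply Lemma \ref{lem-peak} at the last vertex where it is attained. Either the largest norm decreases, or it is attained fewer times. Norms are well ordered, so the process stops.
\end{proof}

\subsection*{Step 3: Get a cut function from a tuple}
For a rational subset $R$, consider the relation $\{(x,y):x^{-1}y\in R\}$ on $F$, and put
$$d_R(A)=\rho(A,A^c)+\rho(A^c,A).$$
For a sofic set $L$, consider the relation $L$ on $\partial F$. Each $A\in\CB$ accumulates on a clopen set $\partial A\subset\partial F$, and $A\mapsto\partial A$ respects the Boolean operations. Put
$$d_L(A)=\rho(\partial A,\partial A^c)+\rho(\partial A^c,\partial A).$$
For a tuple $\CO$, let $d_\CO$ be the sum of these functions over its entries. Write $\Vert\cdot\Vert_\CO$ for the associated norm, and $|\CO|=\Vert X\Vert_\CO$ for the norm of our fixed basis. The construction commutes with automorphisms, so
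\begin{equation}\label{eq-equivariant}
\Vert\phi(X)\Vert_\CO=|\phi^{-1}(\CO)|.
\end{equation}

\begin{lemma}\label{lem-finite}
The function $d_\CO$ is a cut function, and an upper bound for $|\CO|$ can be computed. The number of tuples of a given length with $|\CO|\le m$ is bounded by a computable function of $m$.
\end{lemma}

\begin{proof}
It suffices to consider a single entry. For $z\in X^\pm$, let $H_z$ be the matrix with rows $C(z)^c$ and columns $C(z)$ in the case of $R$, and with rows $\partial C(z)^c$ and columns $\partial C(z)$ in the case of $L$. Translating by $z^{-1}$ exchanges the two sides of the cut, so
$$|\CO|=\sum_{z\in X^\pm}\rank H_z.$$
The rows of $H_z$ are indexed by the reduced words $u$ not ending in $z^{-1}$, and its columns by the reduced words $v$ beginning with $z$. These words are finite in the case of $R$, and are left-infinite and right-infinite in the case of $L$. The entry at $(u,v)$ says whether $uv$ belongs to $R$, respectively to $W(L)$.

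Consequently, $H_z$ is a union of product sets, one for each state of an automaton for the reduced words of $R$, or for each vertex of a presentation of $L$. This gives a computable bound for $|\CO|$. Every element of $\CB$ is a Boolean combination of translates of the sets $C(z)$. So Lemma \ref{lem-submod} shows that $d_\CO$ takes finite values and is a cut function.

Now suppose that $|\CO|\le m$. The set of continuations of a reduced word $u$ to a reduced word in $R$ is determined by the last letter of $u$, by whether $u\in R$, and by the rows of $u$ in the matrices $H_z$. So the reduced words of $R$ are accepted by an automaton with at most $1+2(2n+1)2^m$ states. In the same way, $W(L)$ has at most $2n\cdot2^m$ non-empty follower sets.
\end{proof}

\subsection*{Step 4: Search a finite graph}

\begin{proof}[Proof of Theorem \ref{thm-tuples}]
Let $\CW$ be the finite symmetric set of those $\tau\in\Aut(F)$ for which $\tau(X)$ is adjacent to $X$. Given tuples $\CO$ and $\CO'$, compute $m\ge|\CO|,|\CO'|$, and a bound $\kappa$ for the number of tuples of this length with norm at most $m$.

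Suppose that $\phi(\CO')=\CO$. By \eqref{eq-equivariant}, both $X$ and $\phi(X)$ have $\Vert\cdot\Vert_\CO$ at most $m$. Lemma \ref{lem-sublevel} then writes $\phi=\tau_1\cdots\tau_l$ with $\tau_j\in\CW$ and
$$|(\tau_1\cdots\tau_j)^{-1}(\CO)|\le m\quad\text{for all }j.$$
In other words, $\phi$ labels a path from $\CO$ to $\CO'$ in a graph with at most $\kappa$ vertices, whose vertices are tuples and whose edges are labelled by $\CW$. So if $\CO$ and $\CO'$ lie in the same orbit, they differ by a product of at most $\kappa$ elements of $\CW$. We test all these products using (R1) and (R3). Taking $\CO'=\CO$, we see that the stabiliser is generated by those products of at most $2\kappa+1$ elements of $\CW$ which fix $\CO$.

It remains to prove that the stabiliser is finitely presented. Let $\CX$ be the graph spanned by the bases which minimise $\Vert\cdot\Vert_\CO$. It is connected and locally finite. The stabiliser acts freely on its vertices, with finitely many orbits by \eqref{eq-equivariant} and Lemma \ref{lem-finite}. Thus it suffices to show that $\CX$ becomes simply connected when all loops of length at most $6$ are filled in.

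Fix $Y_0\in\CX$, and let $d_0(A)$ be the number of edges leaving $A$ in the Cayley tree of $Y_0$. This is a cut function. The norm it gives to a basis $Y$ is the total $Y$-length of the elements of $Y_0$. This is minimal exactly when $Y$ equals $Y_0$ up to order and inversion. Now take a loop in $\CX$ based at $Y_0$, and reduce its peaks with respect to the $\BN^2$-valued cut function $(d_\CO,d_0)$. Each application of Lemma \ref{lem-peak} stays in $\CX$ and changes the loop across a loop of length at most $6$. At the end, every vertex equals $Y_0$ up to order and inversion. Such vertices are pairwise adjacent, so the loop is a product of triangles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} when $\partial\Sigma\neq\emptyset$]
Let $L_\partial$ be the set of axes of the boundary curves, taken with both orientations. It is sofic. By the Dehn--Nielsen--Baer theorem \cite[Theorem 8.8]{FM}, $\Map^\pm(\Sigma)$ is the stabiliser of $L_\partial$ in $\Out(\pi)$. Run (R4) on the two families, pad the chains with empty sets so that they have the same length, append $L_\partial$ to both, and apply Theorem \ref{thm-tuples}. The stabiliser of a family in $\Map^\pm(\Sigma)$ is the quotient of the stabiliser of its tuple by the finitely generated group of inner automorphisms. So it too is finitely presented.
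\end{proof}

\section{The algorithm for closed surfaces}\label{sec-closed}

Now let $\Sigma$ be closed, so that $\Map^\pm(\Sigma)=\Out(\pi)$ \cite[Theorem 8.1]{FM}. Fix a hyperbolic metric on $\Sigma$, and identify $\partial\pi$ with the circle $S=\partial\BH^2$. We write $\const$ for positive constants, possibly different at each occurrence, which depend only on $\Sigma$, $X$ and the metric. A \emph{geodesic} is now a complete geodesic of $\BH^2$. An \emph{arc} is a non-empty connected proper subset of $S$; it may be open, closed or half-open. We denote unions of consecutive arcs by juxtaposition.

A closed invariant set $L$ is a relation on $S$, and $\rho$, $K$ and $N$ refer to this relation. No decomposition of the circle into two arcs need have finite cut-rank, so the method of the last section does not apply. Instead we extract a finite set of curves from $L$.

\subsection*{Step 1: Compare rank and size}
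Two arcs are \emph{far} if they lie in the ideal boundaries of two half-planes at distance $1$ from each other. Put
$$r(L)=1+\sup\{\rho(I,J)\ :\ I,J\text{ far arcs}\}.$$
If $I$ and $J$ are any arcs with disjoint closures, then $I\times J$ is a finite union of products of far arcs. Hence
\begin{equation}\label{eq-box}
\rho(I,J)\le c(I,J)\cdot r(L),
\end{equation}
where $c(I,J)$ depends only on the orbit of the pair $(I,J)$ under the isometry group of $\BH^2$.

\begin{lemma}\label{lem-size}
A closed invariant set $L$ is sofic if and only if $r(L)$ is finite. Each of $r(L)$ and $\size(L)$ is bounded by a computable function of the other.
\end{lemma}

\begin{proof}
Let $I,J$ be far. All geodesics from $I$ to $J$ meet one ball of radius $\const$. So every line from $I$ to $J$ passes through one of $\const$ many vertices of the Cayley graph. Fix one of these vertices $g$, and a vertex $s$ of a presentation of $L$. The endpoints of the lines which can be read in the presentation so as to be at $s$ when they are at $g$ form a product set contained in $L$. Thus $L\cap(I\times J)$ is a union of at most $\const\cdot\size(L)$ product sets. This bounds $r(L)$.

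Conversely, the endpoints of the lines through the identity form a compact subset of $\partial^2\pi$. So we can partition $S$ into finitely many arcs $I_j$, and choose arcs $J_j$ with $\overline{I_j}\cap\overline{J_j}=\emptyset$, such that every line through the identity which starts in $I_j$ ends in $J_j$. Consider a left-infinite geodesic word, drawn as a ray from $\xi\in I_j$ to the identity. Its follower set in $W(L)$ is determined by its set of geodesic continuations, by $j$, and by the row of $\xi$ in the matrix $L\cap(I_j\times J_j)$. There are $\const$ many possibilities for the first two. By \eqref{eq-box} there are at most $2^{\const\cdot r(L)}$ for the third.
\end{proof}

\subsection*{Step 2: Find the curves}
Fix a sofic set $L$ and write $r=r(L)$. Let $I,J$ be arcs with disjoint closures. Let $P$ be the component of $S\setminus(I\cup J)$ which leads from $I$ to $J$ in the positive direction. Define
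$$\mu(I,J)=\dim\frac{N(IPJ)}{N(IP)+N(PJ)},\qquad \nu(I,J)=\mu(I,J)+\mu(J,I).$$
The two summands of $\nu$ correspond to the two components of $S\setminus(I\cup J)$. So $\nu$ does not depend on the orientation of $S$.

\begin{lemma}\label{lem-measure}
The function $\nu$ is additive when either of its arguments is cut into two arcs. Moreover $\nu(I,J)\le c'(I,J)\cdot r$, where $c'(I,J)$ depends only on the isometry class of $(I,J)$.
\end{lemma}

\begin{proof}
Let $I=I_1I_2$ with $I_2$ adjacent to $P$, and consider the spaces
$$N(IP)+N(PJ)\ \subset\ N(IP)+N(I_2PJ)\ \subset\ N(IPJ).$$
The second inclusion has codimension $\mu(I_1,J)$. By the modular law and \eqref{eq-meet},
$$N(I_2PJ)\cap\big(N(IP)+N(PJ)\big)=N(I_2P)+N(PJ).$$
So the first inclusion has codimension $\mu(I_2,J)$. This proves that $\mu$ is additive in the first variable, and the second variable is treated in the same way.

For the bound, cut each component of $S\setminus(I\cup J)$ at an interior point. The circle then consists of consecutive arcs $I,P_1,P_2,J,Q_2,Q_1$, where $P=P_1P_2$. Write $u\in N(IPJ)$ as $u=u_1+u_2$, with $u_1\in E(IP_1)$ and $u_2\in E(P_2J)$. Impose the conditions
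$$K(u_1,\cdot)=0\text{ on }JQ_2,\qquad K(u_2,\cdot)=0\text{ on }Q_1I.$$
They define a subspace of codimension at most $\rho(IP_1,JQ_2)+\rho(P_2J,Q_1I)$, and both ranks are bounded by \eqref{eq-box}. Since $K(u,\cdot)$ vanishes on $Q_2Q_1$, the conditions imply that $K(u_1,\cdot)$ and $K(u_2,\cdot)$ both vanish there. Hence $u_1\in N(IP)$ and $u_2\in N(PJ)$.
\end{proof}

In particular $\nu$ is monotone, and it is at most $\const\cdot r$ on far pairs. We say that the geodesic with endpoints $\xi,\eta$ is a \emph{strand} of $L$ if $\nu(I,J)>0$ for all open arcs $I\ni\xi$ and $J\ni\eta$ with disjoint closures.

\begin{lemma}\label{lem-strands}
\leavevmode
\begin{enumerate}
\item The strands are the lifts of a finite set $\Gamma(L)$ of closed geodesics of $\Sigma$, of total length at most $\const\cdot r$.
\item We have $\Gamma(\phi(L))=\phi(\Gamma(L))$ for all $\phi\in\Map^\pm(\Sigma)$.
\item If no strand joins $\overline I$ to $\overline J$, then $\nu(I,J)=0$. If exactly one does, then $\nu(I,J)\le\const\cdot r$.
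\end{enumerate}
\end{lemma}

\begin{proof}
By additivity, at most $\nu(I,J)$ strands join the interior of $I$ to the interior of $J$. The geodesics meeting a fixed compact fundamental domain are covered by the interiors of $\const$ many products of far arcs. So at most $\const\cdot r$ strands meet this domain. The set of strands is $\pi$-invariant, and each strand meets infinitely many translates of the domain. Hence each strand has non-trivial stabiliser, and (1) follows.

An automorphism $\phi$ of $\pi$ extends to a homeomorphism of $S$ which takes $L$ to $\phi(L)$. The definition of $\nu$ involves only the relation and the topology of $S$. This gives (2).

If no strand joins $\overline I$ to $\overline J$, then by compactness we can cut $I\times J$ into finitely many products of arcs on which $\nu$ vanishes. If there is exactly one such strand, first remove a small product of far arcs around it. This gives (3).
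\end{proof}

For example, let $L$ be the set of axes of a finite family of curves. Then $N(A)$ is spanned by the points of $A$ other than the starting points of axes which end outside $A$. So $\mu(I,J)$ counts the axes between $I$ and $J$, and $\Gamma(L)$ is the family we started with.

\subsection*{Step 3: Bound the rank across geodesics which cross no strand}

\begin{lemma}\label{lem-wall}
Let $g$ be a geodesic which crosses no strand of $L$. Let $p,q$ be its endpoints, and $A,B$ the components of $S\setminus\{p,q\}$. Then $\rho(A,B)\le\const\cdot r$.
\end{lemma}

\begin{proof}
For $u\in E(S)$, let $u_A$ be the part of $u$ supported in $A$, and let $\Theta(u)$ be the function $K(u_A,\cdot)$ on $B$. The linear map $\Theta$ vanishes on $N(A)$ and on $E(B)$. We have to bound the dimension of $\Theta(E(A))$.

Choose two half-planes at distance $1$ from $g$ which are exchanged by the reflection in $g$. Let $A'\subset A$ and $B'\subset B$ be their ideal boundaries, and let $I\ni p$ and $J\ni q$ be the two remaining arcs. This configuration is unique up to isometry. The elements $u\in E(A)$ such that $K(u,\cdot)$ vanishes on $B'$ form a subspace of codimension at most $r$, and they belong to $N(IA'J)$. By Lemma \ref{lem-measure}, $N(IA')+N(A'J)$ has codimension at most $\const\cdot r$ in $N(IA'J)$. By symmetry, it is therefore enough to bound the dimension of $\Theta(N(C))$ for $C=IA'$. Note that $p$ is an interior point of the arc $C$ and that $q\notin\overline C$.

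Fix a finite set $B_0\subset B$. Let $O\ni p$ be a small open arc, with closure in the interior of $C$, which is far from some arc containing $B_0$. Decompose into consecutive arcs
$$C=C_B\,O\,C_A,\qquad O=O_B\,\{p\}\,O_A,$$
where $C_B,O_B\subset B$ and $O_A,C_A\subset A$. Every geodesic from $\overline{C_B}$ to $\overline{C_A}$ crosses $g$, so it is not a strand. By Lemma \ref{lem-strands}(3),
$$N(C)=N(C_BO)+N(OC_A).$$
A strand joining the closure of $O_B\{p\}$ to $\overline{C_A}$ must end at $p$. At most one strand ends at $p$, because distinct lifts of closed geodesics have no common endpoint. Hence $N(O)+N(O_AC_A)$ has codimension at most $\const\cdot r$ in $N(OC_A)$. Likewise, $N(C_BO_B)+N(O)$ has codimension at most $\const\cdot r$ in $N(C_BO)$.

Now $\Theta$ vanishes on $N(O_AC_A)$ and on $N(C_BO_B)$. The restrictions to $B_0$ of the functions in $\Theta(N(O))$ form a space of dimension at most $\rho(O_A,B_0)\le r$. So the restrictions to $B_0$ of the functions in $\Theta(N(C))$ form a space of dimension at most $\const\cdot r$. The bound does not depend on $B_0$, and hence it holds for $\Theta(N(C))$ itself.
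\end{proof}

\subsection*{Step 4: Show that the curves carry all but finitely much information}
Let $\vec L=(L_1,\dots,L_k)$ be a tuple of sofic sets. From now on put
$$r=\sum_ir(L_i),\qquad\Gamma=\Gamma(\vec L)=\bigcup_i\Gamma(L_i),$$
and call every lift of a curve of $\Gamma$ a strand. By Lemma \ref{lem-strands}, $\Gamma$ has length at most $\const\cdot r$, and $\Stab(\vec L)\subset\Stab(\Gamma)$.

\begin{theorem}\label{thm-orbit}
The orbit of $\vec L$ under $\Stab(\Gamma)$ is finite. Its cardinality is bounded by a computable function of $r$.
\end{theorem}

\begin{proof}
We use the standard decomposition of $\Sigma$ determined by $\Gamma$. Take a regular neighbourhood of $\Gamma$ and add the complementary discs. Let $\sigma$ be the union of the simple closed geodesics homotopic to the boundary components of the result. The length of $\sigma$ is at most twice that of $\Gamma$, no curve of $\Gamma$ crosses $\sigma$, and $\Stab(\Gamma)$ preserves $\sigma$. Each component of $\Sigma\setminus\sigma$ is either \emph{empty}, meaning disjoint from $\Gamma$, or \emph{filled} by the curves of $\Gamma$ which it contains.

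A subgroup of $\Stab(\Gamma)$ of index at most $\const$ preserves the orientation of $\Sigma$ and each side of each curve of $\sigma$. On each filled component this subgroup acts through a finite group of mapping classes, and such a group has order at most $\const$. Let $G$ be the common kernel of these actions. Then $G$ has index at most $\const$ in $\Stab(\Gamma)$. By Lemma \ref{lem-size} it suffices to prove that
\begin{equation}\label{eq-goal}
r(\phi^{-1}(L))\le\const\cdot r^2\quad\text{for all $\phi\in G$ and all entries $L$ of $\vec L$.}
\end{equation}

Represent $\phi$ by an automorphism of $\pi$, and denote its extension to $S$ also by $\phi$. The ranks for the relation $\phi^{-1}(L)$ are $\rho^\phi(A,B)=\rho(\phi(A),\phi(B))$. Say that a geodesic \emph{separates} two disjoint subsets of $S$ if they lie in the two different closed arcs which it bounds. The map $\phi$ permutes the strands, and adding a row or a column increases a rank by at most $1$. So Lemma \ref{lem-wall} gives:
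\begin{quote}
$(\star)$ If $A$ and $B$ are separated by a geodesic which crosses no strand, then $\rho(A,B)$ and $\rho^\phi(A,B)$ are at most $\const\cdot r$.
\end{quote}
If $\sigma$ is empty, then either $G$ is trivial or there are no strands, and \eqref{eq-goal} follows. So suppose that $\sigma$ is not empty. We call its lifts \emph{walls}, and the components of their complement \emph{regions}. The limit set $\Lambda$ of a region is the complement of a union of open arcs, its \emph{gaps}, one behind each wall bounding the region.

Let $I$ and $J$ be the ideal boundaries of two half-planes at distance $1$. The walls joining $I$ to $J$ all meet one ball of radius $\const$. So their number $m$ is at most $\const$ times the length of $\sigma$, and hence at most $\const\cdot r$. These walls are disjoint. Removing their endpoints cuts $I$ and $J$ into non-degenerate or empty arcs $I_0,\dots,I_m$ and $J_0,\dots,J_m$. We number them so that a wall separates $I_i$ from $J_0\cup\dots\cup J_{i-1}$, and a wall separates $I_i$ from $J_{i+1}\cup\dots\cup J_m$. By $(\star)$,
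$$\rho^\phi(I,J)\le\const\cdot r^2+\sum_{i=0}^m\rho^\phi(I_i,J_i).$$
It remains to show that $\rho^\phi(I_i,J_i)\le\const\cdot r$.

By $(\star)$ we may assume that $I_i$ and $J_i$ are non-empty and that no wall separates them. Each wall bounds two open arcs, and then at least one of these meets both $I_i$ and $J_i$. The two cannot both do so, since no wall joins $I_i$ to $J_i$. Direct each wall towards the arc which meets both. Start in any region, and cross walls in their direction for as long as possible. If this went on forever, we would get nested arcs shrinking to a point, all meeting both $I_i$ and $J_i$. This is impossible because $I_i$ and $J_i$ have disjoint closures. So we arrive at a region $v$ no gap of which meets both $I_i$ and $J_i$.

Let $\hat I$ be the union of $I_i$ with the gaps of $v$ which meet it, and define $\hat J$ in the same way. These are disjoint arcs with endpoints in the limit set $\Lambda$ of $v$. They are obtained from $I_i$ and $J_i$ by adding at most two gaps each.

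If $v$ covers an empty component, then the geodesic joining the endpoints of $\hat I$ lies in the closure of $v$. It therefore crosses no strand. It separates $\hat I$ from $\hat J$, and $(\star)$ gives the desired bound.

If $v$ covers a filled component, then by the definition of $G$ the map $\phi$ agrees on $\Lambda$ with some $h\in\pi$. Both preserve the orientation of $S$, so $\phi(\hat I)=h\hat I$ and $\phi(\hat J)=h\hat J$. As $L$ is $\pi$-invariant, we get
$$\rho^\phi(I_i,J_i)\le\rho(\hat I,\hat J)\le\rho(I_i,J_i)+\const\cdot r\le\const\cdot r.$$
In the second inequality we applied $(\star)$ to the walls of the added gaps, and in the third we used that $I_i$ and $J_i$ are far. This proves \eqref{eq-goal}.
\end{proof}

\subsection*{Step 5: Check a finite list of candidates}
We need the following special case of \cite[Theorem 4]{DG}. Given two finite ordered tuples $\vec\gamma,\vec\gamma\,'$ of conjugacy classes in a hyperbolic group, one can decide whether an automorphism carries $\vec\gamma$ to $\vec\gamma\,'$. One can also compute a finite generating set of the group of automorphisms fixing $\vec\gamma$.

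\begin{proof}[Proof of Theorem \ref{thm-main} when $\Sigma$ is closed]
Run (R4) to replace the two families by tuples $\vec L$ and $\vec L'$ of the same length. By Lemma \ref{lem-size} we can compute an upper bound for $r$ which is valid for both. This gives upper bounds for the number of curves in $\Gamma(\vec L)$ and $\Gamma(\vec L')$, and for their word lengths. It also gives a bound $\kappa$ for the cardinality of the orbit in Theorem \ref{thm-orbit}. We do not need to compute $\Gamma(\vec L)$ itself.

List the finitely many pairs $(\vec\gamma,\vec\gamma\,')$ of tuples of conjugacy classes which satisfy these bounds, including the pair of empty tuples. For each pair, decide whether an automorphism carries $\vec\gamma$ to $\vec\gamma\,'$. If so, find one such automorphism $\psi$ by enumeration, taking the identity when $\vec\gamma=\vec\gamma\,'$, and compute a symmetric generating set of $\Stab(\vec\gamma)$. Our \emph{candidates} are the automorphisms $\psi\circ\tau$, where $\tau$ is a product of at most $2\kappa+1$ of these generators. Use (R3) to check whether some candidate carries $\vec L$ to $\vec L'$.

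Suppose that $\phi(\vec L)=\vec L'$ for some automorphism $\phi$. Order and orient the curves of $\Gamma(\vec L)$ to get a tuple $\vec\gamma$. By Lemma \ref{lem-strands}(2), the pair $(\vec\gamma,\phi(\vec\gamma))$ is on our list, and the associated $\psi$ satisfies $\psi^{-1}\phi\in\Stab(\vec\gamma)$. So $\psi^{-1}(\vec L')$ lies in the orbit of $\vec L$ under $\Stab(\vec\gamma)$. This orbit has at most $\kappa$ elements, so $\psi^{-1}(\vec L')$ is reached from $\vec L$ by a product of at most $\kappa$ generators. Hence some candidate works, and the algorithm is correct.

Now take $\vec L'=\vec L$. The successful candidates include Schreier generators of $\Stab(\vec L)\cap\Stab(\vec\gamma)$. By the previous paragraph they also include a representative of each coset of this subgroup in $\Stab(\vec L)$. So they generate $\Stab(\vec L)$.

Finally, the group $G$ from the proof of Theorem \ref{thm-orbit} is finitely presented. Indeed, the Dehn twists about $\sigma$ generate a finitely generated abelian normal subgroup, and the quotient is the product of the pure mapping class groups of the empty components. Both $G$ and $\Stab(\vec L)$ have finite index in $\Stab(\Gamma)$. So $\Stab(\vec L)$ is finitely presented as well.
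\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-structure}]
Let $\vec L$ be the chain of $\CC$, and put $\Gamma(\CC)=\Gamma(\vec L)$. The claims follow from Lemma \ref{lem-chain}, Lemma \ref{lem-strands}(2) and Theorem \ref{thm-orbit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-pA}]
Let $L$ be a non-empty member of the chain of the family. By Lemma \ref{lem-chain} it suffices to show that $L=\partial^2\pi$. A pseudo-Anosov mapping class preserves no non-empty finite set of curves, so $L$ has no strands.

Take $(\xi,\eta)\in L$, and any $h\in\pi$ whose axis separates $\xi$ from $\eta$. By Lemma \ref{lem-wall}, the matrix of $L$ across this axis has finitely many distinct rows, and $h$ permutes them. So there is $j\ge1$ such that $(h^{jl}\xi,\eta)\in L$ for all $l\in\BZ$. Since $L$ is closed, $(h^+,\eta)\in L$. The points $h^+$ obtained in this way are dense in $S$. Hence $(\zeta,\eta)\in L$ for every $\zeta\neq\eta$. The orbit of $\eta$ under $\pi$ is dense, and we conclude that $L=\partial^2\pi$.
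\end{proof}

\end{document}
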